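\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ext}{\mathrm{ext}\,}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}
\title{Screening of Excluded Volume in Dense Systems of Self-Avoiding Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Flory predicted that a polymer surrounded by a positive density of other polymers has the size of a random walk. We prove this for the standard grand canonical lattice model of a polymer solution or melt, which consists of mutually avoiding nearest-neighbour self-avoiding walks with fugacity $x$ per bond and $t$ per chain. In every dimension $d\geq3$, and for every $x$ above the critical value $1/\mu$, the mean-square end-to-end distance lies between two constant multiples of the mean chain length, uniformly in the long-chain limit $t\to0$. Thus the size exponent is $1/2$ throughout the dense phase. The proof quenches a graph that records where chains can exchange tails, and compares the chains with a random walk on this graph. To show that the graph is well connected, we develop local surgeries that work at every density.
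\end{abstract}

\section{Introduction}

The subject of this paper is the size of a linear polymer that is surrounded by other polymers. An isolated chain in a good solvent is swollen by self-avoidance: in three dimensions, the mean-square size of an $N$-bond chain is believed to grow like $N^{2\nu}$ with $\nu\approx0.588$. Flory \cite{Fl} argued in 1949 that the swelling disappears in a melt, since a chain that expands to avoid itself runs into other chains instead. The mean-square size should then be of order $N$. This prediction, known as \textit{Flory's ideality hypothesis}, is one of the foundations of polymer physics \cite{dG}. It is supported by Edwards' theory of screening \cite{Ed}, by neutron scattering \cite{Co}, and by simulations, which also reveal slowly decaying corrections \cite{Wi}.

We use the lattice version of the grand canonical model of des Cloizeaux \cite{dC}. This is the $n=0$ case of the $O(n)$ model in a magnetic field, and it is also the usual model of equilibrium polymerization \cite{WKP}. A configuration is a collection of disjoint self-avoiding walks, with weight $x$ for each bond and $t$ for each walk. Let $\mu$ be the connective constant. If $x>1/\mu$ and $t\to0$, then the chains become long while the density stays positive. Our main result is that in this regime, for $d\geq3$, the mean-square end-to-end distance $R^2$ and the mean chain length $N$ satisfy
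\begin{equation}\label{eq.main}
 cN\;\leq\;R^2\;\leq\;CN ,
\end{equation}
with constants that depend only on $d$ and $x$.

Earlier rigorous work on supercritical self-avoiding walks shows that they are dense. Madras \cite{Ma95} proved that walks crossing a cube have length proportional to its volume when $x>1/\mu$. Duminil-Copin, Kozma and Yadin \cite{DKY} proved that such walks leave only logarithmic holes. For a single isolated walk, Hara and Slade \cite{HS} proved diffusive behaviour when $d\geq5$, where there is no swelling to be screened. We know of no earlier proof of either inequality in (\ref{eq.main}) for this model in any dimension $d\geq3$.

The proof has two parts. Firstly, two chains that run in opposite directions along a unit square can exchange tails there without changing the weight. We quench the graph formed by the chains and a family of such squares, which we call the \textit{skeleton}, and average over the exchanges. This leads to an exact comparison with a random walk on the skeleton. The first-moment part of the comparison is related to Chan's theorem \cite{Ch} that a rotor walk started from a uniform spanning forest has the Green function of a random walk. The orientations of the chains act as a divergence-free drift, so the upper bound calls for an $H_{-1}$ estimate, as in the theory of doubly stochastic environments \cite{KT}. We bound this norm by a constant plus a small multiple of the quantity being estimated.

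Secondly, we must show that the skeleton is well connected. Strict self-avoidance is the obstacle here, because a crowded region may have no room for a new exchange. We show that in a typical large ball one can create an exchange between any two strands without altering how the strands are connected. We then adapt the sprinkling argument of Benjamini and Tassion \cite{BT}.

The scope of the result is as follows.

\noindent$\bullet$ It holds for all $x>1/\mu$. There is no assumption of high density, weak repulsion, long steps or high dimension.

\noindent$\bullet$ The lower bound is not due to a few exceptional chains. A positive fraction of the monomers lie on chains of diameter at least $c\sqrt N$.

\noindent$\bullet$ Chain lengths fluctuate in this ensemble. We do not treat chains of one prescribed length, and we do not prove that $R^2/N$ converges.

\smallskip
Section \ref{sec.model} defines the model and states the results, including the connectivity estimate. Section \ref{sec.size} deduces (\ref{eq.main}) from that estimate. Section \ref{sec.surgery} contains the surgeries, and Section \ref{sec.connect} uses them to prove the connectivity estimate; these two sections do not depend on Section \ref{sec.size}. Section \ref{sec.disc} discusses what remains open.

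\section{The Lattice Model}\label{sec.model}

\subsection{Definitions}

Fix $d\geq3$ and $x>1/\mu$, and let $0<t\leq1$. We work on the torus $\T=(\Z/L\Z)^d$, with $V=L^d$ sites. Constants $c,C$ never depend on $t$ or $L$, and $L$ is taken large after all other parameters have been chosen.

We write $e_1,\ldots,e_d$ for the coordinate vectors, $|v|$ for the $\ell^1$ norm of a vector, and $\|f\|$ for the $\ell^2$ norm of a function. Let
\[
 B_n=\{v:|v|\leq n\},\qquad S_n=\{v:|v|=n\},\qquad \Lambda_n=[-n,n]^d\cap\Z^d .
\]
Their translates by $z$ are $B_n(z)$, $S_n(z)$ and $\Lambda_n(z)$.

A \textit{configuration} $\omega$ is a set of nearest-neighbour edges, called \textit{bonds}, whose connected components are self-avoiding paths, called \textit{chains}. Cycles are not allowed. The sites of the chains are \textit{monomers}, and other sites are \textit{vacant}. If $\omega$ has $|\omega|$ bonds and $\kappa(\omega)$ chains, then its probability $P(\omega)$ is proportional to $x^{|\omega|}t^{\kappa(\omega)}$. Let $X(\gamma)$ be the end-to-end vector of a chain $\gamma$. This vector and the diameter of $\gamma$ are measured after lifting $\gamma$ to $\Z^d$. We define
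\[
 N=\frac{E|\omega|}{E\kappa(\omega)},\qquad
 R^2=\frac{E\sum_\gamma|X(\gamma)|^2}{E\kappa(\omega)} .
\]

A bond is \textit{inside} a set $\Delta$ if both of its ends are in $\Delta$. The \textit{pieces} of $\Delta$ are the components formed by the monomers in $\Delta$ and the bonds inside $\Delta$. We write $P(\,\cdot\,|\,\ext\Delta)$ for the probability conditioned on all bonds that are not inside $\Delta$. Bounds on such probabilities are uniform in the conditioning. They can therefore be multiplied, or used in the Azuma--Hoeffding inequality, for events determined inside disjoint sets.

A unit square in the directions $e_1,e_2$ is \textit{marked} if the first two coordinates of its lowest corner are even numbers in $[0,L-2]$. Distinct marked squares are disjoint. Suppose that the chains have been oriented. A \textit{switch} is a marked square that contains exactly two bonds, which lie on opposite sides and point in opposite directions. Two disjoint paths are \textit{linked} if, however they are oriented, some switch contains a bond of each. For example, they are linked if they run through one marked square in the same direction and through another in opposite directions.

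\subsection{Results}

\begin{thm}\label{thm.main}
Let $d\geq3$ and $x>1/\mu$. There are positive constants $t_0,c,C$ such that the following hold for $0<t\leq t_0$ and all $L\geq L_0(t)$.\\
(a) $E|\omega|\geq cV$ and $N\geq c\log(1/t)$.\\
(b) $cN\leq R^2\leq CN$.\\
(c) The expected number of monomers on chains of diameter at least $c\sqrt N$ is at least $cV$.
\end{thm}

Part (a) follows from Lemma \ref{lem.basic}. Parts (b) and (c) follow from Propositions \ref{prop.upper} and \ref{prop.lower}. These rely on the next estimate, whose proof appears in Section \ref{sec.connect}.

\begin{defi}
Given $K$, a site $z$ is {\em sound} if\\
(S1) any two pieces of $\Lambda_{3K}(z)$ that meet $\Lambda_{K+1}(z)$ are joined by a sequence of pieces of $\Lambda_{3K}(z)$, each linked to the next; and\\
(S2) if $\Lambda_{K+1}(z)$ contains a monomer, then so does $\Lambda_K(z)$.
\end{defi}

\begin{prop}\label{prop.sound}
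For all large $K$ and all $t\leq t_0(K)$,
\[ P(z\hbox{ is not sound}\,|\,\ext\Lambda_{4dK}(z))\leq K^{-3d}. \]
\end{prop}

\subsection{Elementary properties}

Set $\ell=(\log L)^2$. Part (a) of the following lemma goes back to \cite{Ma95}.

\begin{lem}\label{lem.basic}
(a) For large $b$, the sum of $x^{|\gamma|}$ over self-avoiding walks in $\Lambda_b$ joining two given opposite corners is at least $e^{cb^d}$.\\
(b) There is a constant $\eta>0$ such that $P(|\omega|\leq\eta V)\leq e^{-cV}$.\\
(c) $E\kappa(\omega)\leq CV/\log(1/t)$.\\
(d) With probability at least $1-V^{-4}$, every chain has at most $\ell$ bonds.
\end{lem}
\pf (a) Bridges have growth rate $\mu$ \cite{HW}. Take two $k$-step bridges in direction $e_1$ that have the commonest endpoint. Follow the first by a step $e_1$ and then by the reversed mirror image of the second (as in Section 4.3 of \cite{Ma22}). This gives $\mu^{2k-o(k)}$ walks from $0$ to a common point $he_1$, all lying in $[0,h]\times[-k,k]^{d-1}$. Fix $k$ so that their total weight, including one further joining step, is at least $2$. Fill $\Lambda_b$, apart from a bounded margin, with parallel tubes. Concatenate such walks along each tube, and connect successive tubes in the margin using $O(b^{d-1})$ steps in all.

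(b) By (a), the partition function is at least $te^{cV}$. For small $\eta$, the sets of at most $\eta V$ edges have total weight at most $e^{cV/2}$.

(c) The partition function is at least $1$, so $P(\kappa\geq\epsilon V)\leq(1+x)^{dV}t^{\epsilon V}$. Take $\epsilon=2d\log(1+x)/\log(1/t)$.

(d) Let $p$ be the probability that a given site $v$ is an end of a chain with more than $k$ bonds. Number the bonds from $v$, and delete any $j$ of those numbered $2,4,\ldots,2\lfloor k/2\rfloor$. This multiplies the weight by $(t/x)^j$, and each outcome has at most $(2d)^j$ preimages. Multiplying by $(4d)^{-j}$ and summing over $j$ gives $p\,(1+t/(4dx))^{\lfloor k/2\rfloor}\leq2$. Now take $k=\lfloor\ell\rfloor$ and sum over $v$. \epf

\section{Proofs of the Size Bounds}\label{sec.size}

\subsection{Quenching the skeleton}

Orient the chains independently and uniformly, so that each runs from a \textit{source} to a \textit{sink}. Let $j(z)=\pm1$ if $\{z,z+e_d\}$ is a bond pointing in direction $\pm e_d$, and let $j(z)=0$ otherwise. For $A:\T\to\mathbb{R}$, let $A(\gamma)$ be the sum of $j(z)A(z)$ over the bonds $\{z,z+e_d\}$ of $\gamma$, and let
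\[ Q(A)=E\sum_\gamma A(\gamma)^2 . \]
When $A\equiv1$, the number $A(\gamma)$ is the last coordinate of $X(\gamma)$.

A switch with bonds $p\to q$ and $p'\to q'$ has \textit{entries} $p,p'$ and \textit{exits} $q,q'$. Its other state has bonds $p\to q'$ and $p'\to q$. The \textit{skeleton} is the oriented configuration with the states of its switches forgotten. A \textit{resolution} is a choice of these states, and it is \textit{valid} if it has no cycle. All valid resolutions have the same skeleton and the same weight. Hence, given the skeleton, the oriented configuration is a uniformly chosen valid resolution.

The following objects depend only on $A$ and the skeleton. For a function $f$ on the monomers, let $\Pi f(v)$ be the average of $f$ over the one or two possible successors of $v$, with $\Pi f=0$ at sinks. Let $a(v)$ be the contribution to $A(\gamma)$ of the bond leaving $v$. It is zero at sinks and at entries of switches. A sink can be reached from every monomer, so there is a unique $\phi$ with
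\[ \phi=a+\Pi\phi . \]
If $w$ is a possible successor of $v$, let $\beta(w)=\phi(w)-\Pi\phi(v)$, and let $\beta=0$ at sources. Then $\beta$ vanishes except at exits, and $\beta(q)=-\beta(q')$ at each switch. We extend these functions by zero to vacant sites, and define
\[ \mathcal{E}=\sum_{s\ \mathrm{source}}\phi(s)^2+\|\beta\|^2 . \]

\begin{lem}\label{lem.identity}
(a) For each bond $v\to w$ we have $\phi(v)-\phi(w)=a(v)-\beta(w)$. At each switch, $\phi(q)-\phi(q')=\beta(q)-\beta(q')$.\\
(b) $\mathcal{E}\leq\|A\|^2+2\sum_zj(z)A(z)\phi(z)$.\\
(c) $Q(A)\leq E\mathcal{E}$.\\
(d) Suppose that $A(z)=\psi(z+e_d)-\psi(z)$, where $\psi:\T\to\mathbb{R}$ depends only on $z_d$. Then $Q(A)=E\mathcal{E}$. Also, $\psi(v)+\phi(v)$ is the conditional expectation, given the skeleton, of $\psi$ at the sink of the chain through $v$.
\end{lem}
\pf Part (a) is immediate. At a switch, $\phi(q)^2+\phi(q')^2$ exceeds $(\Pi\phi(p))^2+(\Pi\phi(p'))^2$ by $\beta(q)^2+\beta(q')^2$. Therefore
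\[
 \mathcal{E}=\|\phi\|^2-\|\Pi\phi\|^2=\sum_va(v)\,(\phi+\Pi\phi)(v)
 =\sum_zj(z)A(z)\,[\phi(z)+\phi(z+e_d)] .
\]
When $j(z)\neq0$ we have $|\phi(z+e_d)-\phi(z)|=|A(z)|$. This gives (b).

Fix a monomer $v$. Split it into $v^-$, which receives its incoming bond, and $v^+$, which emits its outgoing bond. Let $\mathcal{R}_v$ be the set of resolutions that have no cycle after this splitting. It consists of the valid resolutions and those whose only cycle passes through $v$. For each of them, let $\gamma_v$ be the set of monomers that follow $v^+$, where $v^-$ counts as $v$. Write $\beta(\gamma_v)$ for the sum of $\beta$ over this set.

A switch contributes to $\beta(\gamma_v)$ only if $\gamma_v$ contains exactly one of its exits. In that case its two bonds lie on different paths of the split graph. Changing its state exchanges their tails, creates no cycle, and makes $\gamma_v$ contain just the other exit. This is an involution that reverses the contribution of the switch. Hence the sum of $\beta(\gamma_v)$ over $\mathcal{R}_v$ is zero; that is,
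\begin{equation}\label{eq.cancel}
 \sum_{\mathrm{valid}}\beta(\gamma_v)=-\sum_{\mathcal{O}\ni v}\beta(\mathcal{O}),
\end{equation}
where the right-hand sum is over resolutions having exactly one cycle $\mathcal{O}$, which contains $v$.

By (a), a chain $\gamma$ with source $s$ has $A(\gamma)=\phi(s)+\beta(\gamma_s)$. Thus
\[
 \sum_\gamma A(\gamma)^2=\mathcal{E}+2\sum_{s\ \mathrm{source}}\phi(s)\beta(\gamma_s)+2\sum_v\beta(v)\beta(\gamma_v).
\]
A source lies on no cycle, so (\ref{eq.cancel}) gives
\[
 \sum_{\mathrm{valid}}\Big(\sum_\gamma A(\gamma)^2-\mathcal{E}\Big)=-2\sum_{\mathcal{O}}\beta(\mathcal{O})^2\leq0 ,
\]
with the last sum over all resolutions having exactly one cycle. This proves (c). In case (d), summing (a) around a cycle gives $\beta(\mathcal{O})=A(\mathcal{O})=0$, so equality holds. The left side of (\ref{eq.cancel}) then vanishes, and the final assertion follows by summing (a) from $v$ to its sink. \epf

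\subsection{Large-scale geometry}

A \textit{skeleton path} is a path each of whose steps is a bond, traversed in either direction, or a jump between the two exits of a switch.

\begin{lem}\label{lem.geom}
For small $t$ there is an event $\Omega$, with $P(\Omega^c)\leq V^{-3}$, on which every chain has at most $\ell$ bonds. On $\Omega$ there are a set $\mathcal{G}$ of chains, a map $\rho$ from $\T$ to the monomers, and numbers $1\leq D(z)\leq C\ell$, with the following properties.\\
(i) $\Omega$, $\mathcal{G}$, $\rho$ and $D$ do not depend on the orientations.\\
(ii) $E[D(z)^p;\Omega]\leq C_p$ for every $p$.\\
(iii) If $z$ is on a chain of $\mathcal{G}$, then $\rho(z)=z$. If $z$ is on any other chain, then that chain lies in $\Lambda_{D(z)}(z)$.\\
(iv) If $z$ and $z'$ are neighbours, then a skeleton path in $\Lambda_{D(z)}(z)$ joins $\rho(z)$ to $\rho(z')$.
\end{lem}

We use the following fact here and in Section \ref{sec.connect}; see \cite{Ti}. If $Y\subset\Z^d$ is finite and connected, then its \textit{outer boundary} (the sites adjacent to $Y$ that are joined to infinity off $Y$) is $*$-connected, meaning connected by steps of supremum norm one.

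\medskip
\pf Fix a large $K$ and let $t\leq t_0(K)$. Suppose that the cluster of unsound sites containing $z$ has diameter at least $CK(k-1)$. Then it contains $k$ sites, beginning with $z$, whose cubes $\Lambda_{4dK}$ are disjoint and each of which is within $CK$ of an earlier one. There are at most $(CK^d)^k$ such sets. By Proposition \ref{prop.sound}, this event has probability at most $(CK^{-2d})^k$.

Thus, with probability at least $1-V^{-4}$, all clusters have diameter at most $\ell$. The \textit{hull} of such a cluster consists of the cluster and the sites that it encloses. The same estimate shows that $z$ lies in such a hull with probability at most $CK^{-d}$, even given $\ext\Lambda_{4\ell}(z)$. Apply the Azuma--Hoeffding inequality to each translate of a maximal set of sites with disjoint cubes $\Lambda_{4\ell}$. If $K$ is large, we find that the hulls cover fewer than $\eta V$ sites, with probability at least $1-V^{-4}$. Let $\Omega$ be the event that these statements hold, that $|\omega|>\eta V$, and that no chain has more than $\ell$ bonds.

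Let $G$ be the complement of the hulls. Its sites are sound. The maximal hulls are disjoint and their outer boundaries lie in $G$, so $G$ is $*$-connected. On $\Omega$ it contains a monomer. By (S2), $\Lambda_K(z)$ therefore contains a monomer for every $z\in G$. By (S1), for $*$-adjacent $z,z'\in G$, all monomers of $\Lambda_K(z)\cup\Lambda_K(z')$ are joined by skeleton paths in $\Lambda_{3K}(z)$.

Let $\mathcal{G}$ consist of the chains that meet $G$, and let $\rho(z)=z$ on these chains. For other $z$, let $\rho(z)$ be a monomer in $\Lambda_K(z^*)$, where $z^*=z$ if $z\in G$, and otherwise $z^*$ is in the outer boundary of the maximal hull containing $z$. Let $D(z)$ be $4K$ plus the largest diameter of a hull within distance one of $z$. A chain through a site of a maximal hull either reaches its outer boundary or stays in the hull. This gives (iii) and (iv), and the cluster estimate gives (ii). \epf

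For $f\geq0$, let $f^*(z)$ be the sum of $f$ over $\Lambda_{D(z)}(z)$. The function $f^*/D^{d+1}$ is bounded by the convolution of $f$ with the summable kernel $C(1+|z|)^{-d-1}$. Hence, for any $F$,
\begin{equation}\label{eq.star}
 \sum_z|F(z)|\,f^*(z)\leq C\,\|f\|\,\|FD^{d+1}\| .
\end{equation}

\subsection{The upper bound}

\begin{prop}\label{prop.upper}
For small $t$, we have $Q(A)\leq C\|A\|^2$ for every $A$. In particular, $R^2\leq CN$.
\end{prop}
\pf Let $\Gamma$ be the supremum of $Q(A)$ over $\|A\|=1$. It is finite, since $\T$ is finite. Fix $A$ with $\|A\|=1$. Put $u=|a|+|\beta|$ and $W=1+E\mathcal{E}$, and note that $\|u\|^2\leq2(1+\mathcal{E})$.

By Lemma \ref{lem.identity}(a), $|\phi(v)|$ is at most the sum of $u$ over the chain through $v$. Hence $\|\phi\|\leq V\|u\|$ always, and $\|\phi\|\leq2\ell\|u\|$ on $\Omega$. The first bound and Lemma \ref{lem.identity}(b) give $\mathcal{E}\leq CV^2$, so that $E[\mathcal{E};\Omega^c]\leq1$.

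On $\Omega$, let $f=\phi\circ\rho$. Let $g(z)=j(z)A(z)$ if $z$ is on a chain of $\mathcal{G}$, and let $g(z)=0$ otherwise. Lemmas \ref{lem.identity} and \ref{lem.geom} give
\begin{equation}\label{eq.three}
 \mathcal{E}\leq1+2\sum_z|A(z)|u^*(z)+2\sum_zg(z)f(z),\qquad |\nabla f(e)|\leq2u^*(z),
\end{equation}
where $\nabla f(e)$ is the increment of $f$ along any edge $e$ at $z$. By (\ref{eq.star}), the first sum has expectation at most $C\sqrt W$.

Given the unoriented configuration, the chains contribute to $g$ with independent signs. So for every nonrandom function $k$,
\begin{equation}\label{eq.signs}
 E\Big[\Big(\sum_zk(z)g(z)\Big)^2;\Omega\Big]\leq Q(kA)\leq\Gamma\,\|kA\|^2 .
\end{equation}

Let $f_i(z)$ be the average of $f$ over the cube with lowest corner $z$ and $\min(2^i,L)$ sites per side, and let $\bar f$ be the average over $\T$. Transporting one uniform distribution to the next, one coordinate at a time, gives
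\[ f_i(z)-f_{i+1}(z)=\sum_ek_i(e,z)\nabla f(e). \]
Here $k_i$ is nonrandom, $|k_i|\leq C2^{-i(d-1)}$, and $k_i(e,z)=0$ unless $e$ is within $C2^i$ of $z$. With $F_i(e)=\sum_zk_i(e,z)g(z)$, we obtain
\begin{equation}\label{eq.scales}
 \sum_zg(z)f(z)=\bar f\sum_zg(z)+\sum_i\sum_eF_i(e)\nabla f(e).
\end{equation}
On $\Omega$ we have $\bar f^{\,2}\leq C\ell^d\|\phi\|^2/V\leq C\ell^{d+2}\|u\|^2/V$. By (\ref{eq.signs}), the first term on the right of (\ref{eq.scales}) has expectation $o(1)\sqrt{\Gamma W}$ as $L\to\infty$, uniformly in $A$.

Write $\langle F\rangle=E[\|F\|^2;\Omega]^{1/2}$, and evaluate $D$ on an edge at its lower endpoint. By (\ref{eq.star}) and (\ref{eq.three}), the $i$-th remaining term has expectation at most $C\sqrt W\langle F_iD^{d+1}\rangle$. We bound this in two ways. First, $|F_i|$ is at most the nonrandom function $\sum_z|k_i(\cdot,z)A(z)|$, whose norm is at most $C2^i$. Therefore
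\[ \langle F_iD^{d+1}\rangle\leq C2^i . \]
Second, (\ref{eq.signs}) gives $\langle F_i\rangle^2\leq C\Gamma2^{-i(d-2)}\leq C\Gamma2^{-i}$, because $d\geq3$. Use this where $D^{d+1}\leq2^{i/4}$. Elsewhere use the nonrandom bound and a high moment of $D$. The result is
\[ \langle F_iD^{d+1}\rangle\leq C2^{-i/4}\sqrt\Gamma+C2^{-i}. \]
Taking the first bound for $i\leq I$ and the second for $i>I$ yields
\[ W\leq C+C\sqrt W\,\big(2^I+(2^{-I/4}+o(1))\sqrt\Gamma\,\big). \]
Since $Q(A)\leq W$, it follows that $\Gamma\leq C4^I+(C2^{-I/2}+o(1))\Gamma$. Choosing $I$ to be a large constant gives $\Gamma\leq C$.

Finally, take $A\equiv1$. By symmetry of the coordinates, $E\sum_\gamma|X(\gamma)|^2\leq CV$. Since $E|\omega|\geq cV$, we have $R^2\leq CN$. \epf

\subsection{The lower bound}

\begin{prop}\label{prop.lower}
For small $t$, we have $R^2\geq cN$, and Theorem \ref{thm.main}(c) holds.
\end{prop}
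\pf Let $k\in(0,1/2]$ be a multiple of $2\pi/L$. Apply Lemma \ref{lem.identity}(d) with $\psi(z)=\cos(kz_d)$. With $h=\lfloor1/k\rfloor$ we have $\sum_z|\psi(z+he_d)-\psi(z)|\geq cV$.

By Lemma \ref{lem.identity}(a), the function $\psi+\phi$ changes by $\beta(w)$ along a bond $v\to w$, and by $\beta(q)-\beta(q')$ between exits. On $\Omega$, the function $f=(\psi+\phi)\circ\rho$ therefore satisfies
\[ |f(z+e_d)-f(z)|\leq2|\beta|^*(z),\qquad |f(z)-\psi(z)|\leq kD(z)+|\phi|^*(z). \]
Summing over $z$, using (\ref{eq.star}) and taking expectations gives
\[ cV\leq Ch\sqrt{V\,E\|\beta\|^2}+CkV+C\sqrt{V\,E\|\phi\|^2}. \]
Now $E\|\beta\|^2\leq Q(A)$ and $|A(\gamma)|\leq\min(k|X(\gamma)|,2)$. We bound $\phi$ using Lemma \ref{lem.identity}(d) and Jensen's inequality. Writing $\mathrm{diam}(v)$ for the diameter of the chain through a monomer $v$, we obtain
\begin{equation}\label{eq.lower}
 c_0V\leq E\sum_\gamma\min(|X(\gamma)|,1/k)^2+k^2V+E\sum_v\min(k\,\mathrm{diam}(v),1)^2
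\end{equation}
for a constant $c_0>0$.

First take $k=2\pi/L$. The last two terms are $o(V)$ by Lemma \ref{lem.basic}(d). Hence $E\sum_\gamma|X(\gamma)|^2\geq c_0V/2\geq c_0E|\omega|/2$, which says that $R^2\geq cN$.

Next put $\lambda=2/\sqrt{c_0}$, and choose $k$ between $\lambda/\sqrt N$ and $2\lambda/\sqrt N$. This is possible because $N\leq2\ell$. The first term of (\ref{eq.lower}) is at most $N\,E\kappa/\lambda^2\leq c_0V/4$. So is the second when $t$ is small, since $N$ is then large. The third term is therefore at least $c_0V/2$. It follows that the expected number of monomers with $k\,\mathrm{diam}(v)\geq\sqrt{c_0}/2$ is at least $c_0V/4$. \epf

\section{Local Surgery}\label{sec.surgery}

We shall erase the bonds inside the octahedron $B_n$ and reconnect the loose ends. The difficulty is that $S_{n-1}$ is smaller than $S_n$, so the ends may not all be able to step inward. The first lemma shows that a few gaps among them are enough.

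\subsection{Routing through an octahedron}

A \textit{diagonal of length $r$} is a subset of $S_n$ of the form $\{v+k(e-e'):0\leq k<r\}$, where $e$ and $e'$ are perpendicular unit vectors of $\Z^d$. A set is \textit{$r$-porous} if it contains no such diagonal. The sites $\pm ne_i$ are the \textit{poles}. Let $Z$ be the set of sites of $S_n$ with at most one coordinate of modulus $r$ or more. These sites lie within $2dr$ of the poles, and $|Z|\leq Cr^{d-1}$. For $Y\subset S_n$, let $\partial Y$ be its set of neighbours in $S_{n-1}$.

\begin{lem}\label{lem.hall}
If $n\geq dr$ and $Y\subset S_n$ is $r$-porous, then
\[ |\partial Y|\geq\Big(1-\frac dn\Big)|Y|+\frac{|Y\setminus Z|}{d^2r}. \]
\end{lem}
\pf For $y\in\partial Y$ and a unit vector $e$ with $y\cdot e>0$, give the pair $(y,e)$ the weight $(y\cdot e)/(n-1)$. The total weight is $|\partial Y|$. For each $v\in Y$, the pairs with $y+e=v$ have total weight at least $(n-d)/(n-1)\geq1-d/n$.

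For $v\in Y\setminus Z$, choose perpendicular $e,e'$ with $v\cdot e\geq n/d$ and $v\cdot e'\geq r$. There is a first $k<r$ with $v+k(e-e')\notin Y$. Write this site as $y+e$. Then $y+e'\in Y$, so $y\in\partial Y$. The pair $(y,e)$ has weight at least $1/d$ and was not counted above. Each such pair arises from at most $dr$ sites $v$. \epf

\begin{lem}\label{lem.route}
There is a $\delta=\delta(d)>0$ such that the following holds for all large $n$. Let $r,M\leq n^{1/(4d)}$. Suppose that $T\subset S_n$ is $r$-porous and has at most $\delta M^{d-1}$ sites in each cube of side $M$. Partition $T$ into pairs and singletons. Then there are disjoint paths, one joining each pair and one starting from each singleton, that lie in $B_{n-1}\setminus\{0\}$ apart from their ends in $T$. Any two prescribed paths can be required to be linked.
\end{lem}
\pf Let $s=\lfloor n/(20d)\rfloor$. The \textit{ports} are the sites with last coordinate $s$ whose other coordinates are multiples of $4$ in $[0,s/(10d)]$. They lie on the top face of $\Lambda_s$. We shall send mass greater than $|T|-1$ from $T$ to the ports, avoiding the rest of $\Lambda_s$, so that the \textit{load} of each site (the mass that visits it) is at most one. By integrality of maximum flows, this gives $|T|$ disjoint paths from $T$ to the ports.

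(\textit{i}) \textit{The first step.} Take $\theta=cr^{1-d}$ with $2\theta|Z|<1$ and $\theta\leq1/(4d^2r)$. For large $n$ we have $d/n\leq\theta$. Put mass $1$ at each site of $T\setminus Z$ and mass $1-2\theta$ at each site of $T\cap Z$. By Lemma \ref{lem.hall}, each $Y\subset T$ has mass at most $(1-\theta)|\partial Y|$. By the weighted form of Hall's theorem, the mass can be moved to $S_{n-1}$ so that each site receives at most $1-\theta$.

(\textit{ii}) \textit{Spreading the mass.} For each of the $2d$ unit vectors $e$, let $\chi_e(y)$ be proportional to $(y\cdot e-n/(2d))_+$, normalized so that $\sum_e\chi_e=1$. These functions have Lipschitz constant $C/n$ on $B_n\setminus B_{0.9n}$. Let $h=\lfloor\sqrt n\rfloor$.

The mass at $y\in S_{n-1}$ independently chooses $e$ with probability $\chi_e(y)$, a uniform $U\in\{h+1,\ldots,2h\}$, and a uniform vector $w$ perpendicular to $e$ with entries in $\{0,\ldots,M-1\}$. It takes $U$ steps in direction $-e$, then moves by $w$ along a fixed shortest path, and then continues in direction $-e$ until it reaches $S_{n-4h}$.

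Fix $e$, $w$, and a site $v$ with $|v|=n-1-m$. The first leg can visit $v$ from only one $y$, and only if $U\geq m$. The third leg can visit $v$ from only one $y$, and only if $U\leq m+dM$. The second leg can visit $v$ for at most $dM$ pairs $(y,U)$. All these sites $y$ are within $Ch$ of $v$. Averaging over $w$ and summing over $e$, we find that the load of $v$ is at most
\[ (1-\theta)\,(1+CM/h)\,(1+Ch/n). \]
This is at most one, since $M/h$ and $h/n$ are $o(\theta)$. Given $e$, the mass that arrives at a particular site of $S_{n-4h}$ comes from a set of diameter $CM$, and each starting site requires one particular $w$. So each site of $S_{n-4h}$ receives at most $C\delta$.

(\textit{iii}) \textit{Reaching the ports.} The total mass is at most $C\delta n^{d-1}$. We now move it along lattice approximations of straight segments. From $y\in S_{n-4h}$, go to $\alpha y$ with $\alpha$ uniform in $[1/2,3/4]$. This creates load at most $C\delta$ and leaves mass at most $C\delta/n$ per site.

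Next go to a uniform site whose coordinates have moduli in $[2s,3s]$ and the same signs as those of $y$. Then go to another such site, with the last coordinate made positive. Then go to a uniform site that lies directly above a port at a height in $[2s,3s]$. Each segment avoids $\Lambda_s$, because some coordinate keeps modulus at least $2s$ along it. At any fixed fraction of the way along a segment, the mass per site is at most $C\delta/n$, as one sees by conditioning on the farther endpoint. So each segment creates load at most $C\delta$. Finally descend to the port. There are at least $cn^{d-1}$ ports, so this too creates load at most $C\delta$. For small $\delta$, the flow has the required properties.

(\textit{iv}) \textit{Pairing.} The ports form a $(d-1)$-dimensional grid with $k\leq1+s/(40d)$ points per side. Every permutation of this grid can be performed in $2dk$ rounds, each consisting of disjoint exchanges of neighbours. This follows from the bounds $\mathrm{rt}(P_k)\leq k$ and $\mathrm{rt}(G\times G')\leq2\,\mathrm{rt}(G)+\mathrm{rt}(G')$ on the number of rounds needed for a path and for a product of graphs \cite{ACG}.

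Continue our paths down into $\Lambda_s$. Since $d\geq3$, a round can be carried out in two horizontal layers: one path of each exchange steps aside by one unit while the other passes. In this way we bring each pair to adjacent grid positions, using less than a quarter of the cube, and there we join them. Singleton paths simply stop. For the two prescribed paths, we first continue a bounded distance into the empty part of the cube. There we make them run through one marked square in the same direction and through another in opposite directions. \epf

\subsection{Reconnecting arbitrary ends}

The next lemma makes no assumption about the ends, but it gives no control over their pairing. Let $\mathcal{V}(n,\epsilon)$ be the event that the origin is vacant and the end-to-end distances of the pieces of $B_n$ sum to at most $\epsilon n^d$.

\begin{lem}\label{lem.close}
Let $\epsilon>0$ and let $n$ be large. Let $\zeta$ be a configuration with no bond inside $B_n$, and let $o$ be the number of its chains with exactly one end in $B_n$. Then bonds can be added inside $B_n$ to give a configuration in $\mathcal{V}(n,\epsilon)$ that has at most one chain end in $B_n$ if $o\geq1$, and at most two if $o=0$.
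\end{lem}
\pf Call the chain ends in $S_n$ \textit{terminals}. Join the far ends of the $o$ chains in pairs by imaginary connections, leaving one over if $o$ is odd. Two terminals are \textit{partners} if they are the ends of the same path, imaginary connections included.

A \textit{step} extends every terminal by one bond from $S_m$ to $S_{m-1}$. Two terminals may move to the same site if they are not currently partners. They are then joined and cease to be terminals. The following observation will be used repeatedly: if a terminal can choose between two sites, each holding at most one terminal, then at least one choice is allowed.

For $H\geq2$, choose a prime $q>(3H)^{d+1}$ and let
\[ \mathcal{L}_H=\Big\{v:\sum_i(3H)^iv_i\equiv0\pmod q\Big\}. \]
Its sites are more than $H$ apart, and it meets every diagonal of length $q$.

(\textit{i}) \textit{One step.} Fix $k\geq3$, then take $H$ large, and then $m$ large. A \textit{block} is a diagonal in $S_m$ in the first two coordinate directions, of length $i\in[3,k]$, whose sites have $|v_1|,|v_2|\geq H$. Its \textit{interior} consists of the $i-1$ sites of $S_{m-1}$ adjacent to two sites of the block. Suppose that we are given \textit{reserved} subsets of $S_{m-1}$, at mutual distance at least $H$. Each is either the interior of a block or a single site at distance at least $H$ from the poles. We claim that there is a step in which the terminals of each of these blocks move to its interior, and no other terminal moves to a reserved site.

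In a block, the first site and the last $i-2$ sites are sent to distinct interior sites. The second site then has two choices, so the observation applies.

Let $\Sigma$ be the set of sites of $\mathcal{L}_2\cap S_m$ that are not poles and are farther than $3$ from the reserved sets. Each has at least two inner neighbours, none of them reserved or adjacent to another site of $\Sigma$. By the observation, terminals in $\Sigma$ can be moved last. So it suffices to match the sites outside $\Sigma$ and the blocks to distinct unreserved inner neighbours. These sites form an $r$-porous set, where $r$ depends only on $k$ and $d$.

We check Hall's condition for a set $Y$ of these sites. We may assume that $Y$ is connected through common neighbours. There are three cases.
\begin{itemize}
\item If $\partial Y$ contains no reserved site, then Lemma \ref{lem.hall} gives $|\partial Y|\geq|Y|-d|Z|/m>|Y|-1$.
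\item If $|Y|>H/4$, then $\partial Y$ meets at most $C|Y|/H$ reserved sets. For large $H$, the resulting loss $Ck|Y|/H$ is smaller than the gain in Lemma \ref{lem.hall}.
\item Otherwise $Y$ has diameter at most $H/2$ and $\partial Y$ meets just one reserved set. If this is a single site, then $Y\cap Z=\emptyset$, so Lemma \ref{lem.hall} gives $|\partial Y|\geq|Y|+1$. If it is the interior of a block, then $v\mapsto v-\mathrm{sgn}(v_1)e_1$ maps $Y$ injectively to unreserved sites.
\end{itemize}
This proves the claim.

(\textit{ii}) \textit{Thinning the terminals.} Let $\delta'>0$ be small, let $k$ be large in terms of $\delta'$, and let $M=\lfloor n^{1/(5d)}\rfloor$. A \textit{round} begins by choosing a maximal $2H$-separated family of blocks of length $k$ that have $|v_1|,|v_2|\geq2H$ and contain at least three terminals each. It then makes $k-2$ steps, replacing each block by its interior after each step. Every chosen block shrinks to two sites, so at least one join occurs in it.

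Let $\Delta$ be a cube of side $M$. All but $O(M^{d-2})$ sites of $\Delta\cap S_m$ can be covered by at most $CM^{d-1}/k$ disjoint blocks of length $k$ with $|v_1|,|v_2|\geq2H$. Suppose that $\Delta$ holds at least $\delta'M^{d-1}/2$ terminals. Then at least $\delta'M^{d-1}/(4k)$ of these blocks hold three or more. By maximality, the round makes at least $c'M^{d-1}$ joins within bounded distance of $\Delta$, where $c'>0$ does not depend on $n$. Only $O(M^{d-2})$ terminals are within bounded distance of the faces of $\Delta$. Initially $\Delta$ holds at most $CM^{d-1}$ terminals. Hence, after a number of rounds that does not depend on $n$, every such cube holds at most $2\delta'M^{d-1}/3$ terminals.

Make one more step, reserving the sites of $\mathcal{L}_H$ at distance at least $H$ from the poles. The terminals now form an $r'$-porous set, with $r'$ independent of $n$, and each cube of side $M$ holds at most $\delta'M^{d-1}$ of them.

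(\textit{iii}) \textit{Finishing.} Use Lemma \ref{lem.route} to join all paths that still have terminals into a single path. If $o$ is even and positive, also join its two ends. The resulting cycle contains an imaginary connection, so no real cycle is formed. The number of ends in $B_n$ is as stated. The pieces completed in (\textit{ii}) have total length $O(n^{d-1})$. At most $C\delta'n^{d-1}$ other pieces contain a bond, and each has end-to-end distance at most $2n$. Thus $\mathcal{V}(n,\epsilon)$ holds if $\delta'$ is small. \epf

\subsection{Consequences for the measure}

\begin{cor}\label{cor.finite}
For each $\epsilon>0$ and all large $n$, there is a $c(n)>0$ such that $P(\mathcal{V}(n,\epsilon)\,|\,\ext B_n)\geq c(n)$ for all $t\leq1$.
\end{cor}
\pf Let $\zeta$ consist of the bonds not inside $B_n$. If it has no terminals, add nothing. Otherwise use Lemma \ref{lem.close}. In any completion of $\zeta$, the number of ends in $B_n$ has the parity of $o$, and it is at least two if $o=0$ and terminals exist. So our completion has the fewest possible chains. Its weight is therefore at least a constant times the weight of each of the boundedly many others. \epf

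The idea of filling a hole to show that it is unlikely comes from \cite{DKY}.

\begin{lem}\label{lem.holes}
For large $b$, given $\ext\Lambda_{3db}$, the probability that $\Lambda_{2b}$ contains a monomer while $\Lambda_b$ does not is at most $e^{-cb^d}$.
\end{lem}
\pf Fix a large $n_0$. On this event, let $v$ be a monomer of least norm, so that $b<|v|\leq2db$. In the vacant octahedron $B_{|v|-1}$, choose two disjoint paths of length $O(b)$ from $S_{n_0}(v)$ to opposite corners of $\Lambda_{b/(2d)}$. Choose them to depend only on $v$, and to meet $B_{n_0}(v)$ and the cube only at their ends. Add these paths and any walk in the cube between the two corners. Then erase the bonds inside $B_{n_0}(v)$ and apply Lemma \ref{lem.close} there.

The added path does not change $o$. If $o=0$, then the original chain through $v$ had both ends in $B_{n_0}(v)$. So the number of chains does not increase. The new configuration determines the old one and the added walk, up to $Cb^d$ choices. By Lemma \ref{lem.basic}(a), the probability is at most $Cb^de^{Cb}e^{-cb^d}$. \epf

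Let $m_M$ be the largest number of disjoint subpaths of chains that run in $\Lambda_{2M}$ from $\Lambda_M$ to the boundary of $\Lambda_{2M}$. Clearly $m_M\leq CM^{d-1}$.

\begin{lem}\label{lem.few}
$E(m_M\,|\,\ext\Lambda_{2M})=o(M^{d-1})$ as $M\to\infty$, uniformly in $t\leq1$.
\end{lem}
\pf Take any sequence of these conditional laws with $M\to\infty$. Average each over the translations by sites of $\Lambda_{2M}$, and pass to a subsequential weak limit $\nu$. This is a translation-invariant law on collections of disjoint, possibly infinite, paths in $\Z^d$. It inherits the bound of Corollary \ref{cor.finite}.

There is almost surely no semi-infinite path, because otherwise its sites could send infinite mass to its end in a translation-invariant way. Let $\hat\nu$ be the finite measure obtained from $\nu$ by counting directed bonds that leave the origin along a doubly infinite path. It is invariant under moving one step along the path. By the ergodic theorem, each such directed path has an asymptotic velocity $\xi$, which is the same in the past and in the future. We show that $\xi_1=0$. The other coordinates are treated in the same way.

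Orient the paths with $\xi_1\neq0$ so that $\xi_1>0$. Let $I_n(\omega)$ be the sum of the first coordinates of their steps inside $B_n$. Then
\[ E_\nu I_n=(1+o(1))\,|B_n|\int(\xi_1)_+\,d\hat\nu . \]
Let $\zeta$ consist of the bonds not inside $B_n$. Let $W_n$ be the sum of $|X(\gamma)|$ over the finite paths of $\zeta$ with both ends in $S_n$. For each infinite ray of $\zeta$, multiply the first coordinate of its starting site by the sign of the first coordinate of its outward velocity, and let $Y_n$ be the sum of these products. Each oriented path with a bond inside $B_n$ contributes to $Y_n$ its $e_1$-displacement between its two rays. Hence $|Y_n-I_n(\omega)|\leq W_n$ almost surely.

Both $Y_n$ and $W_n$ depend only on $\zeta$. Given $\zeta$, the event $\mathcal{V}(n,\epsilon)$ has positive probability, and on it $|I_n|\leq\epsilon n^d$. Therefore $|Y_n|\leq\epsilon n^d+W_n$, and so
\begin{equation}\label{eq.flux}
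 I_n\leq\epsilon n^d+2W_n\qquad\hbox{almost surely.}
\end{equation}

We claim that $E_\nu W_n=o(n^d)$. Fix $\alpha>0$. Consider a path counted by $W_n$ that starts at a site $v$ with all $|v_i|>\alpha n$ and has $|X(\gamma)|>\alpha n$. Let $\varsigma$ be the vector of signs of $v$. Follow $\omega$ from $v$ in the direction of this path, and let $\tau$ be the first time at which it ends or enters $\{y:\varsigma\cdot(y-v)<0\}$. Then $\alpha n\leq\tau<\infty$. By translation invariance, the probability of this event tends to zero uniformly in $v$. These paths thus contribute $o(n^d)$ to $E_\nu W_n$. The others contribute at most $C\alpha n^d$, which proves the claim. Since $\epsilon$ in (\ref{eq.flux}) is arbitrary, we conclude that $\xi=0$.

For a directed bond, let $X_k$ be the displacement over the next $k$ steps, stopped at the end of the path. A crossing $v_0,\ldots,v_p$ counted by $m_M$ satisfies $\sum_{i\leq p-k}|v_{i+k}-v_i|\geq k(M-2k)$. So $(M-2k)m_M$ is at most the sum of $|X_k|/k$ over the directed bonds inside $\Lambda_{2M}$. Along our subsequence, the expectation of this sum per site converges to its value under $\nu$. That value tends to zero as $k\to\infty$, because $\xi=0$. \epf

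\section{Connectivity of the Skeleton}\label{sec.connect}

We now prove Proposition \ref{prop.sound}. We use coordinates centred at the site in question, and we condition on $\ext\Lambda_{4dK}$ throughout. By Lemma \ref{lem.holes}, condition (S2) fails with probability at most $e^{-cK^d}$. It remains to treat (S1).

(\textit{i}) \textit{Good cells.} Let $n$ be large, let $b=\lfloor n/(3d)\rfloor$, and call the points of $b\Z^d$ \textit{cells}. For a cell $z$, consider the pieces of $\Lambda_{2n}(z)$ that meet both $B_{n-1}(z)$ and the boundary of $\Lambda_{2n}(z)$. For each, take the site just before its first visit to $B_{n-1}(z)$ and the site just after its last visit, when these exist. Let $T_z\subset S_n(z)$ be the set of these sites. The cell is \textit{good} if

\smallskip
\noindent(C1) $T_z$ satisfies the hypotheses of Lemma \ref{lem.route} with $r=M=\lfloor n^{1/(4d)}\rfloor$; and

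\noindent(C2) if $\Lambda_{2b}(z)$ contains a monomer, then so does $\Lambda_b(z)$.
\smallskip

Given $\ext\Lambda_{2n}(z)$, the probability that $z$ is bad tends to zero as $n\to\infty$. For (C2), this is Lemma \ref{lem.holes}. By Corollary \ref{cor.finite}, applied in disjoint balls of fixed radius, a given diagonal of length $r$ has no vacant site with probability at most $e^{-cr}$. A union bound then gives porosity.

For the remaining part of (C1), fix a large $M_0$. Cover the part of $S_n(z)$ in a cube of side $M$ by at most $C(M/M_0)^{d-1}$ translates of $\Lambda_{M_0}$ taken from a grid. Each piece contributes at most two sites to $T_z$. So the number of sites of $T_z$ in one translate is at most twice the corresponding $m_{M_0}$. By Lemma \ref{lem.few}, we can choose $M_0$ so that the conditional means of these bounds sum to at most $\delta M^{d-1}/2$. The doubled cubes fall into boundedly many families of disjoint cubes. The Azuma--Hoeffding inequality bounds the probability of exceeding $\delta M^{d-1}$ by $Ce^{-cM^{d-1}}$, and again a union bound applies.

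The cube $\Lambda_{2n}(z)$ meets only $C(d)$ of the corresponding cubes of other cells. We can therefore fix $n$ so large that the counting argument in Lemma \ref{lem.geom} applies to bad cells. For large $K$, all clusters of bad cells in $\Lambda_{3K}$ then have diameter at most $K^{1/4}$, except with probability $e^{-cK^{1/4}}$. Also, deleting a chain shows that the probability that some chain lies entirely in $\Lambda_{3K}$ is at most $C(K)t$. Call a configuration \textit{regular} if neither exception occurs.

(\textit{ii}) \textit{Resampling.} Draw a configuration $\sigma$ from our conditional law, and toss an independent fair coin for each cell. A cell in $\Lambda_{2K}$ is \textit{active} if its coin is the only head in $\Lambda_{5n}(z)$. The cubes $\Lambda_{2n}(z)$ of active cells are disjoint. The \textit{pattern} of such a cube records which of the bonds leaving it are connected to each other inside it.

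Resample the bonds inside each active cube, conditionally on its exterior and its pattern, and call the result $\omega$. Given the patterns and the bonds outside these cubes, the weight is a product over the cubes, since the patterns determine all connections outside them. So the cubes are resampled independently, and $\omega$ has the same law as $\sigma$. If neither configuration has a chain entirely in $\Lambda_{3K}$, then their pieces of $\Lambda_{3K}$ correspond bijectively, through the bonds by which they leave $\Lambda_{3K}$.

Fix a regular $\sigma$. Suppose that $z$ is a good cell and that two distinct pieces of $\Lambda_{3K}$ meet $\Lambda_{2b}(z)\subset B_{n-1}(z)$. Erase each piece of $\Lambda_{2n}(z)$ from its first to its last visit to $B_{n-1}(z)$, and restore its connection using Lemma \ref{lem.route}. This keeps the pattern and creates no new chain, and we can make it link the two given pieces. Consequently there is a $p>0$, independent of $K$ and $t$, such that
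\begin{equation}\label{eq.sprinkle}
 P(z\hbox{ is active and its resampling links the two pieces}\,|\,\sigma)\geq p .
\end{equation}
These events are independent for cells at supremum distance more than $10n$.

(\textit{iii}) \textit{Merging.} As in \cite{BT}, we reduce the number of components in successive annuli. Let $s_i=2K-iK^{9/10}$ for $0\leq i\leq I=\lceil d\log_2(7K)\rceil$, so that $s_I>3K/2$. Divide each annulus $\Lambda_{s_{i-1}}\setminus\Lambda_{s_i}$ into at least $K^{1/3}$ concentric shells of width at least $K^{1/2}$. In round $i$, reveal the links created at cells in the middle thirds of these shells. The links revealed so far divide the pieces of $\Lambda_{3K}$ into classes. Let $J_i$ be the number of classes after round $i$ that meet $\Lambda_{s_i}$ in $\sigma$. Then $J_0\leq(7K)^d$.

Suppose that at least two classes meet $\Lambda_{s_i}$ before round $i$, and let $\mathcal{C}$ be one of them. Since $\sigma$ is regular, both $\mathcal{C}$ and another class cross every shell of this annulus. Fix a shell. Take the cells enclosed by its middle surface, together with the bad clusters adjacent to them. The outer boundary of this set of cells is $*$-connected, consists of good cells, and lies in the middle third of the shell. Every crossing piece meets $\Lambda_b(z)$ for some $z$ in this boundary. By (C2), all of these cubes $\Lambda_b(z)$ therefore contain monomers. Following the boundary from $\mathcal{C}$ to the other class, we find a good cell $z$ such that $\Lambda_{2b}(z)$ meets both $\mathcal{C}$ and a different class.

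We have one such cell in each shell. By (\ref{eq.sprinkle}), except with probability $(1-p)^{K^{1/3}}$, round $i$ merges $\mathcal{C}$ with another class that meets $\Lambda_{s_{i-1}}$. If this happens for every such $\mathcal{C}$, then $J_i\leq\max(1,J_{i-1}/2)$. Hence $J_I\leq1$, except with probability $I(7K)^d(1-p)^{K^{1/3}}$.

A piece that meets $\Lambda_{K+1}$ in $\omega$ meets $\Lambda_{K+5n}\subset\Lambda_{s_I}$ in $\sigma$. So (S1) fails for $\omega$ with probability at most
\[ e^{-cK^{1/4}}+2C(K)t+I(7K)^d(1-p)^{K^{1/3}} . \]
Taking $K$ large and then $t$ small proves Proposition \ref{prop.sound}, and completes the proof of Theorem \ref{thm.main}. \epf

\section{Discussion}\label{sec.disc}

We have proved that chains in the grand canonical lattice model have size exponent $1/2$ throughout the dense phase in three or more dimensions. The mechanism is an exact one: exchanging tails makes the ends of a chain behave like the ends of a random walk on the skeleton. The condition $x>1/\mu$ enters only through Lemma \ref{lem.basic}(a), which ensures that the chains are dense. The condition $d\geq3$ is used to route paths past one another and to sum over scales in Proposition \ref{prop.upper}.

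Several questions remain. One expects $R^2/N$ to converge as $t\to0$, and a rescaled chain to converge to Brownian motion run for an exponential time. A proof along the present lines would seem to need uniqueness of the infinite-volume state. Our constants also give no useful information as $x\downarrow1/\mu$, where scaling theory predicts that in three dimensions $R^2/N$ diverges as a power of the inverse density \cite{dG}. Finally, an exchange of tails alters the lengths of the two chains, so a melt in which all chains have exactly the same length requires a further idea.

\begin{thebibliography}{99}
\bibitem{ACG} N. Alon, F.R.K. Chung and R.L. Graham, Routing permutations on graphs via matchings, SIAM J. Discrete Math. 7 (1994), 513--530.
\bibitem{BT} I. Benjamini and V. Tassion, Homogenization via sprinkling, arXiv:1505.06069.
\bibitem{Ch} S.H. Chan, Rotor walks on transient graphs and the wired spanning forest, arXiv:1809.09790.
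\bibitem{Co} J.P. Cotton et al., Conformation of polymer chain in the bulk, Macromolecules 7 (1974), 863--872.
\bibitem{dG} P.-G. de Gennes, \textit{Scaling Concepts in Polymer Physics}, Cornell University Press, 1979.
\bibitem{dC} J. des Cloizeaux, The Lagrangian theory of polymer solutions at intermediate concentrations, J. Physique 36 (1975), 281--291.
\bibitem{DKY} H. Duminil-Copin, G. Kozma and A. Yadin, Supercritical self-avoiding walks are space-filling, arXiv:1110.3074.
\bibitem{Ed} S.F. Edwards, The theory of polymer solutions at intermediate concentration, Proc. Phys. Soc. 88 (1966), 265--280.
\bibitem{Fl} P.J. Flory, The configuration of real polymer chains, J. Chem. Phys. 17 (1949), 303--310.
\bibitem{HW} J.M. Hammersley and D.J.A. Welsh, Further results on the rate of convergence to the connective constant of the hypercubical lattice, Quart. J. Math. Oxford 13 (1962), 108--110.
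\bibitem{HS} T. Hara and G. Slade, Self-avoiding walk in five or more dimensions. I. The critical behaviour, Commun. Math. Phys. 147 (1992), 101--136.
\bibitem{KT} G. Kozma and B. T\'oth, Central limit theorem for random walks in doubly stochastic random environment: $H_{-1}$ suffices, Ann. Probab. 45 (2017), 4307--4347.
\bibitem{Ma95} N. Madras, Critical behaviour of self-avoiding walks that cross a square, J. Phys. A 28 (1995), 1535--1547.
\bibitem{Ma22} N. Madras, Adsorption of lattice polymers with quenched topologies, arXiv preprint, March 2022.
\bibitem{Ti} \'A. Tim\'ar, Boundary-connectivity via graph theory, Proc. Amer. Math. Soc. 141 (2013), 475--480.
\bibitem{WKP} J.C. Wheeler, S.J. Kennedy and P. Pfeuty, Equilibrium polymerization as a critical phenomenon, Phys. Rev. Lett. 45 (1980), 1748--1752.
\bibitem{Wi} J.P. Wittmer et al., Scale-free static and dynamical correlations in melts of monodisperse and Flory-distributed homopolymers, arXiv:1107.4454.
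\end{thebibliography}
\end{document}
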